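\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{mathpazo}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks, linkcolor=blue, citecolor=red, urlcolor=black]{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Prob}{Prob}

\def\co{\colon\thinspace}
\def\bP{\mathbf{P}}
\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\cO{\mathcal{O}}
\def\fg{\mathfrak{g}}
\def\fm{\mathfrak{m}}
\def\reg{\mathrm{reg}}

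\begin{document}

\title{Slope semistability and the degree of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the anticanonical degree of a Fano variety in terms of the Harder--Narasimhan slopes of its tangent sheaf.
If the tangent sheaf of an $n$-dimensional klt Fano variety is slope semistable, we show that the degree is at most $(n+1)^n$, with equality only for $\bP^n$.
This replaces the bound $(2n)^n$ of Ran and Clemens by the optimal one, which Fujita had obtained for K-semistable varieties.
Under the same hypothesis, $\bP^n$ has the most sections of each anticanonical multiple and the largest automorphism group.
We then prove the conjectured bound $(n+1)^n$ for all Fano manifolds of Picard number one and dimension $n\leq 7$, with no stability assumption.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

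We prove two theorems on the anticanonical degree of Fano varieties.

\begin{theorem}\label{T:main}
Let $X$ be a $\QQ$-Fano variety of dimension $n$ whose tangent sheaf is slope semistable with respect to some ample divisor. Then
\[
(-K_X)^n\leq (n+1)^n \qquad\text{and}\qquad h^0(X,-mK_X)\leq \binom{m(n+1)+n}{n} \quad \text{for all $m\geq 1$}.
\]
If any one of these inequalities is an equality, then $X\simeq \bP^n$.
\end{theorem}

Ran and Clemens \cite{RC} obtained the bound $(2n)^n$ for Fano manifolds of Picard number one with semistable tangent bundle. Fujita \cite{fujita-volume} obtained $(n+1)^n$ under the stronger hypothesis of K-semistability.
The inequality behind Theorem \ref{T:main} also gives the sharp bound $\dim \Aut(X)\leq n^2+2n$; see Proposition \ref{P:aut}.

Our method does not require semistability, and this leads to an unconditional statement in low dimensions.

\begin{theorem}\label{T:main-2}
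Let $X$ be a Fano manifold of Picard number one and dimension $n\leq 7$. Then $(-K_X)^n\leq (n+1)^n$, and equality holds only for $X\simeq\bP^n$.
\end{theorem}

This is conjectured for every $n$, and was proved for $n=4$ by Hwang \cite{hwang-degree}.
We do not prove the conjecture in full. What remains is the case where $n\geq 8$ and the tangent bundle is not semistable.

\subsubsection*{Notation}
The ground field is $\CC$, and $\NN$ contains $0$.
A \emph{$\QQ$-Fano variety} is a normal projective variety $X$ with klt singularities and $-K_X$ ample. It is a \emph{Fano manifold} if it is smooth.
We write $X_{\reg}$ for the smooth locus and $T_X$ for the tangent sheaf.
The slope of a bundle on a curve is its degree divided by its rank.
For a Weil divisor $L$ on an $n$-dimensional variety, $\vol(L)=\limsup_m n!\,h^0(mL)/m^n$.
For $y\in\RR_{\geq 0}^n$ we put $|y|=y_1+\cdots+y_n$.

\subsection{The degree of Fano manifolds}\label{S:degree}
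The degree $(-K_X)^n$ of $\bP^n$ is $(n+1)^n$. By classification, no Fano manifold of dimension $n\leq 3$ has larger degree.
In higher dimensions there are projective bundles of much larger degree \cite[Chapter 5]{debarre}.
These have Picard number at least two, and it is a long-standing conjecture that the following question has a positive answer (see \cite{hwang-degree}).

\begin{question}\label{Q1}
Does every $n$-dimensional Fano manifold of Picard number one satisfy $(-K_X)^n\leq (n+1)^n$?
\end{question}

The work of Nadel \cite{nadel}, Campana \cite{campana}, and Koll\'ar, Miyaoka and Mori \cite{KMM} on chains of rational curves gives the bound $(n(n+1))^n$.
Ran and Clemens \cite{RC} improved it in terms of the index, by studying the positivity of sheaves of differential operators.
Theorem \ref{T:main-2}, proved in Section \ref{S:proof-2}, answers Question \ref{Q1} for $n\leq 7$.

\subsection{Two notions of stability}\label{S:stability}
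The bound $(n+1)^n$ also appears in K\"ahler geometry, with no restriction on the Picard number.
Berman and Berndtsson proved it for toric K\"ahler--Einstein Fano varieties \cite{BB}, and Fujita proved it for all K-semistable $\QQ$-Fano varieties \cite{fujita-volume}. The equality case for singular varieties is due to Liu \cite{liu}.
Recent refinements \cite{LM,LMZ} likewise assume K-semistability or a lower bound on the Ricci curvature.

A K\"ahler--Einstein $\QQ$-Fano variety has semistable tangent sheaf \cite{DGP}, but slope semistability is a weaker condition.
For example, the quintic del Pezzo fourfold has stable tangent bundle \cite{PW} and is not K-semistable \cite{fujita-examples}.
Slope semistability is also easier to verify. Among Fano manifolds of Picard number one, it holds for all those of index one \cite{PW} and all those of dimension at most six \cite{PW,hwang-stability}, though not for all \cite{kanemitsu}.
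Comparing the theorems of Fujita and of Ran and Clemens leads to a second question.

\begin{question}\label{Q2}
Does slope semistability of $T_X$ alone imply that $(-K_X)^n\leq (n+1)^n$?
\end{question}

Theorem \ref{T:main} gives a positive answer for every Picard number and every polarization.

\subsection{Slopes along a curve}\label{S:slopes}
We only use the restriction of $T_X$ to a single curve, which is not required to move.

\begin{definition}
Let $X$ be a normal projective variety of dimension $n$. A \textbf{test curve} is a morphism $f\co C\to X_{\reg}$ from a smooth connected projective curve.
Its \textbf{slopes} $\mu_1\geq\cdots\geq\mu_n$ are the slopes of the Harder--Narasimhan quotients of $f^*T_X$, each repeated as many times as the rank of the quotient.
We denote their average by $\mu$, so that $n\mu=\deg f^*(-K_X)$.
\end{definition}

Let $V$ be a finite-dimensional space of sections of a vector bundle on $X_{\reg}$, and let $x\in X_{\reg}$.
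We filter $V$ by the order of vanishing at $x$, and write $r_j(V,x)$ for the dimension of the $j^{th}$ graded piece.

\begin{theorem}\label{T:curve}
Let $X$ be a normal projective variety of dimension $n$, and let $f\co C\to X_{\reg}$ be a test curve with $\mu_n>0$.
\begin{enumerate}
\item Every Weil divisor $L$ with $\ell:=\deg f^*L>0$ satisfies
\[
\vol(L)\leq \Bigl(\frac{n+1}{n}\Bigr)^n\frac{\ell^{\,n}}{\mu_1\cdots\mu_n}.
\]
In particular, $\vol(-K_X)\leq (n+1)^n\prod_{i=1}^n (\mu/\mu_i)$.
\end{enumerate}
Assume in addition that $f^*T_X$ is semistable.
\begin{enumerate}
\setcounter{enumi}{1}
\item Let $E$ be a vector bundle on $X_{\reg}$ such that $f^*E$ is semistable of slope $\nu$, and let $V\subset H^0(X_{\reg},E)$ be finite-dimensional. For all but finitely many $p\in C$,
\[
\sum_{j\geq 0} j\, r_j\bigl(V,f(p)\bigr)\leq \frac{\nu}{\mu}\,\dim V.
\]
\item For every $m\geq 1$, we have $h^0(X,-mK_X)\leq \binom{m(n+1)+n}{n}$.
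\item Suppose $X$ is $\QQ$-Fano. If $(-K_X)^n=(n+1)^n$, or if equality holds in \textup{(3)} for some $m$, then $X\simeq \bP^n$.
\end{enumerate}
\end{theorem}

Theorem \ref{T:main} is a special case. Indeed, suppose that $T_X$ is semistable with respect to an ample divisor $H$.
A general complete intersection curve $C$ of members of a sufficiently large multiple of $H$ is smooth and lies in $X_{\reg}$.
The bundle $T_X|_C$ is semistable by Flenner's restriction theorem \cite{flenner}, and its slope is positive because $-K_X$ is ample.

Part (2) is a form of the classical Pl\"ucker formula for the Wronskian of a linear series on a curve.
The idea of applying semistability of symmetric powers of $T_X$ to sheaves of jets, or dually of differential operators, is already in \cite{RC}, where it controls the \emph{largest} order of vanishing of a section.
Here it controls the \emph{average} order of vanishing.
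The passage from this average to the degree, and to the Seshadri constant in the case of equality, is Fujita's \cite{fujita-volume}.

\begin{remark}\label{R:sharp}
The dependence on the slopes in Part (1) is nearly optimal.
For $n,k\geq 2$, the $n$-dimensional weighted projective space $\bP(1,\dots,1,k)$ has degree $(n+k)^n/k$.
Its smooth locus is the total space of $\cO_{\bP^{n-1}}(k)$.
Take a curve of degree $e$ in the zero section on which $T_{\bP^{n-1}}$ is semistable.
Its slopes are $ke$, taken once, and $ne/(n-1)$, taken $n-1$ times.
The bound in Part (1) therefore exceeds the true degree by the factor $(1+1/n)^n(1-1/n)^{n-1}$. This is independent of $k$ and tends to $1$ as $n\to\infty$.
\end{remark}

\section{Vector fields}\label{S:applications}
Before proving Theorem \ref{T:curve}, we apply it to the tangent bundle itself.
Hwang and Mok conjectured that a Fano manifold of Picard number one has $\dim\Aut(X)\leq n^2+2n$, with equality only for $\bP^n$. They proved this under hypotheses on the variety of minimal rational tangents \cite{HM}.
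The same conclusion follows from semistability, for any Picard number.

\begin{prop}\label{P:aut}
Let $X$ be a normal projective variety of dimension $n$. Suppose that $f^*T_X$ is semistable of positive slope for some test curve $f$.
Then $\dim \Aut(X)\leq n^2+2n$, and equality holds only for $X\simeq\bP^n$.
\end{prop}

\begin{proof}
The Lie algebra of $G:=\Aut^0(X)$ is $\fg:=H^0(X,T_X)$.
Apply Theorem \ref{T:curve}(2) with $E=T_{X_{\reg}}$ and $V=\fg$.
Since $\nu=\mu$, we obtain a point $x\in X_{\reg}$ at which the numbers $r_j=r_j(\fg,x)$ satisfy
\[
\sum_{j\geq 2}(j-1)\,r_j\leq r_0.
\]
As $r_0\leq n$ and $r_1\leq n^2$, it follows that $\dim\fg\leq n^2+2n$.

If equality holds, then $(r_0,r_1,r_2)=(n,n^2,n)$ and $r_j=0$ for $j\geq 3$.
Put $U=T_xX$. The leading terms of the elements of $\fg$ span a graded Lie algebra
\[
\operatorname{gr}\fg=U\oplus\mathfrak{gl}(U)\oplus N
\]
of polynomial vector fields on $U$, where $N\subset \Sym^2U^\vee\otimes U$ is an $n$-dimensional $\mathfrak{gl}(U)$-submodule.
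Let $\epsilon$ be the Euler vector field.
The module $\Sym^2U^\vee\otimes U$ is the direct sum of $U^\vee\epsilon$ and the divergence-free part. The latter is zero for $n=1$, and is irreducible of dimension $n(n-1)(n+2)/2>n$ for $n\geq 2$.
Hence $N=U^\vee\epsilon$. So $\operatorname{gr}\fg$ is the algebra $\mathfrak{sl}_{n+1}$ of projective vector fields on $U\subset\bP^n$.

Choose $\xi\in\fg$ with leading term $\epsilon$.
Then $\operatorname{ad}\xi$ acts on the three graded pieces by the scalars $-1$, $0$ and $1$.
Its eigenspaces therefore split the filtration and give an isomorphism of Lie algebras $\fg\simeq\operatorname{gr}\fg$.
Under this isomorphism, the fields vanishing at $x$ correspond to the parabolic subalgebra of $\mathfrak{sl}_{n+1}$ that fixes a point of $\bP^n$.
Thus $G$ is semisimple, the stabilizer of $x$ is parabolic, and the orbit of $x$ is isomorphic to $\bP^n$.
This orbit is closed and has dimension $n$, so it equals $X$.
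\end{proof}

\begin{remark}
By the results recalled in \S\ref{S:stability}, the conjecture of Hwang and Mok therefore holds for all Fano manifolds of Picard number one that have index one or dimension at most six.
\end{remark}

\section{The average order of vanishing}\label{S:proof}

\subsection{Initial monomials along a test curve}\label{S:initial}
Fix a test curve $f\co C\to X_{\reg}$, and let
\[
0=F_0\subset F_1\subset\cdots\subset F_s=f^*T_X
\]
be the Harder--Narasimhan filtration, with quotients $G_t=F_t/F_{t-1}$.
Divide $\{1,\dots,n\}$ into consecutive blocks $B_1,\dots,B_s$ whose sizes are the ranks of $G_1,\dots,G_s$.
For $i\in B_t$, the number $\mu_i$ is then the slope of $G_t$.

\subsubsection{Types and weights}
The \emph{type} and the \emph{weight} of an exponent $\alpha\in\NN^n$ are
\[
\tau(\alpha)=\Bigl(\sum_{i\in B_1}\alpha_i,\ \dots,\ \sum_{i\in B_s}\alpha_i\Bigr)\in\NN^s
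\qquad\text{and}\qquad
w(\alpha)=\sum_{i=1}^n\mu_i\alpha_i.
\]
The weight depends only on the type, so we also write $w(\tau)$.
A type $\tau$ \emph{precedes} a type $\tau'$ if
\begin{itemize}
\item $|\tau|<|\tau'|$, or
\item $|\tau|=|\tau'|$ and $\tau$ is lexicographically larger than $\tau'$.
\end{itemize}
We order exponents by their types. Among exponents of the same type, the lexicographically larger one comes first.
This total order on $\NN^n$ is compatible with addition, and every non-empty subset has a first element.

\subsubsection{Adapted coordinates}
Let $p\in C$. Local analytic coordinates $z_1,\dots,z_n$ centered at $f(p)$ are \emph{adapted} if, for every $t$, the fiber of $F_t$ at $p$ is spanned by the $\partial/\partial z_i$ with $i\in B_1\cup\cdots\cup B_t$.

Let $E$ be a vector bundle on $X_{\reg}$, and let $V\subset H^0(X_{\reg},E)$ be finite-dimensional.
Trivialize $E$ near $f(p)$ and expand the elements of $V$ in adapted coordinates.
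Let $V_{\geq\tau}(p)$ be the subspace of sections with no term whose type precedes $\tau$. Let $V_{>\tau}(p)$ be the subspace of those that also have no term of type $\tau$.
We put
\[
r_\tau(p)=\dim V_{\geq\tau}(p)/V_{>\tau}(p),
\qquad\text{so that}\qquad
r_j\bigl(V,f(p)\bigr)=\sum_{|\tau|=j}r_\tau(p).
\]

\begin{definition}
Suppose $E$ is a line bundle. The \textbf{initial exponent} $\init(\sigma)$ of a non-zero section $\sigma$ is the first exponent occurring in its expansion.
We write $\init(V)\subset\NN^n$ for the set of initial exponents of the non-zero elements of $V$.
\end{definition}

The set $\init(V)$ has $\dim V$ elements, and exactly $r_\tau(p)$ of them have type $\tau$.
Moreover, $\init(\sigma\sigma')=\init(\sigma)+\init(\sigma')$.

Everything in this paper rests on the next lemma.

\begin{lemma}\label{L:key}
Suppose $f^*E$ is semistable of slope $\nu$. Then for all but finitely many $p\in C$,
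\[
\sum_\tau r_\tau(p)\,w(\tau)\leq \nu\,\dim V.
\]
In particular, if $E$ is a line bundle, then $\sum_{\alpha\in\init(V)}w(\alpha)\leq \deg(f^*E)\,\dim V$.
\end{lemma}

\begin{proof}
Fix a point of $f(C)$. Choose $N$ so large that no non-zero element of $V$ vanishes there to order greater than $N$.
Let $J$ be the pullback to $C$ of the bundle of $N$-jets of sections of $E$.
Taking jets gives an $\cO_C$-linear map
\[
V\otimes\cO_C\longrightarrow J.
\]
It is injective on one fiber, hence injective as a map of sheaves.

The order of vanishing filters $J$ by subbundles with quotients $\Sym^j(f^*\Omega_X)\otimes f^*E$, where $0\leq j\leq N$.
The annihilators $F_t^\perp$ filter $f^*\Omega_X$ by subbundles with quotients $G_t^\vee$.
In adapted coordinates, the fiber of $F_t^\perp$ is spanned by the $dz_i$ with $i\in B_{t+1}\cup\cdots\cup B_s$.
A linear change of coordinates preserving this flag takes a monomial of type $\tau$ to a combination of monomials whose types do not precede $\tau$.
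Therefore the jets with no term of type preceding $\tau$ form a subbundle $J_{\geq\tau}\subset J$. Define $J_{>\tau}$ similarly. For $|\tau|\leq N$, we have
\[
J_{\geq\tau}/J_{>\tau}\simeq \Sym^{\tau_1}(G_1^\vee)\otimes\cdots\otimes\Sym^{\tau_s}(G_s^\vee)\otimes f^*E.
\]
In characteristic zero, tensor products and symmetric powers of semistable bundles on a curve are semistable \cite[\S 6.4]{lazarsfeld}.
Hence $J_{\geq\tau}/J_{>\tau}$ is semistable of slope $\nu-w(\tau)$.

Let $K_{\geq\tau}$ and $K_{>\tau}$ be the preimages of $J_{\geq\tau}$ and $J_{>\tau}$ in $V\otimes\cO_C$.
The quotient $K_{\geq\tau}/K_{>\tau}$ is a subsheaf of $J_{\geq\tau}/J_{>\tau}$. If its rank is $r_\tau$, then its degree is at most $r_\tau(\nu-w(\tau))$.
These quotients are the graded pieces of a finite filtration of the trivial bundle $V\otimes\cO_C$, so
\[
0=\sum_\tau\deg\bigl(K_{\geq\tau}/K_{>\tau}\bigr)\leq\sum_\tau r_\tau\bigl(\nu-w(\tau)\bigr)
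=\nu\dim V-\sum_\tau r_\tau w(\tau).
\]

It remains to compare $r_\tau$ with $r_\tau(p)$.
The sheaf $K_{\geq\tau}$ is the kernel of the map of bundles $V\otimes\cO_C\to J/J_{\geq\tau}$, and the kernel of this map on the fiber at $p$ is $V_{\geq\tau}(p)$. The same holds for $K_{>\tau}$.
Outside a finite subset of $C$, each of these finitely many maps has its generic rank, and then $r_\tau(p)=r_\tau$ for all $\tau$.
\end{proof}

We now turn the lemma into a bound on volumes.
Assume $\mu_n>0$, and let $L$ be a Weil divisor with $\ell=\deg f^*L>0$.
Since $X$ is normal, $H^0(X,mL)$ is the space of sections of a line bundle on $X_{\reg}$.
Call $p\in C$ \emph{very general} if the conclusion of Lemma \ref{L:key} holds at $p$ for all the spaces $H^0(X,mL)$ with $m\geq 1$. This excludes only countably many points.

Let $\Prob$ be the probability measure on the simplex $\{y\in\RR^n_{\geq 0} : |y|\leq 1\}$ with density $(n+1)!\,(1-|y|)$.

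\begin{lemma}\label{L:count}
Let $p\in C$ be very general. Let $R\subset\RR^n_{\geq 0}$ be a convex polyhedron such that $\init\bigl(H^0(X,mL)\bigr)\subset mR$ for all $m\geq 1$.
Put $\lambda=(n+1)\ell/n$. Then
\[
\vol(L)\leq\frac{\lambda^n}{\mu_1\cdots\mu_n}\,
\Prob\Bigl\{y : \Bigl(\frac{\lambda y_1}{\mu_1},\dots,\frac{\lambda y_n}{\mu_n}\Bigr)\in R\Bigr\}.
\]
\end{lemma}

\begin{proof}
Write $A_m=\init\bigl(H^0(X,mL)\bigr)$ and $u_+=\max(u,0)$. By Lemma \ref{L:key},
\[
\frac{m\ell}{n}\,\#A_m\leq\sum_{\alpha\in A_m}\bigl(m\lambda-w(\alpha)\bigr)
\leq\sum_{\alpha\in mR\cap\NN^n}\bigl(m\lambda-w(\alpha)\bigr)_+ .
\]
Because every $\mu_i$ is positive, $(\lambda-w)_+$ has compact support in $\RR^n_{\geq 0}$.
Divided by $m^{n+1}$, the right-hand side is a Riemann sum for this function. Hence
\[
\vol(L)\leq\frac{n\cdot n!}{\ell}\int_R\bigl(\lambda-w(x)\bigr)_+\,dx
=\frac{(n+1)!}{\lambda}\int_R\bigl(\lambda-w(x)\bigr)_+\,dx.
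\]
The substitution $x_i=\lambda y_i/\mu_i$ gives the stated bound.
\end{proof}

\subsection{Proof of Theorem \ref{T:curve}}
Part (1) is Lemma \ref{L:count} with $R=\RR^n_{\geq 0}$.

From now on $f^*T_X$ is semistable, so that $w(\alpha)=\mu|\alpha|$. Part (2) is then Lemma \ref{L:key}.

For the remaining parts, take $L=-K_X$, so that $\ell=n\mu$. Fix a very general point $p\in C$, and put $x=f(p)$ and $A_m=\init\bigl(H^0(X,-mK_X)\bigr)$.
Lemma \ref{L:key} reads
\begin{equation}\label{E:average}
\sum_{\alpha\in A_m}\bigl(|\alpha|-mn\bigr)\leq 0.
\end{equation}

Let $D_m=\{\alpha\in\NN^n : |\alpha|\leq m(n+1)\}$. This set has $\binom{m(n+1)+n}{n}$ elements.
They correspond to the monomials of degree $m(n+1)$ in $n+1$ variables, so by symmetry each coordinate has average $m$ on $D_m$.
Thus $\sum_{\alpha\in D_m}(|\alpha|-mn)=0$. Subtracting this from \eqref{E:average} gives
\[
(m+1)\,\#(A_m\setminus D_m)\leq\sum_{\alpha\in A_m\setminus D_m}\bigl(|\alpha|-mn\bigr)
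\leq\sum_{\alpha\in D_m\setminus A_m}\bigl(|\alpha|-mn\bigr)\leq m\,\#(D_m\setminus A_m).
\]
If $\#A_m\geq\#D_m$, then $\#(A_m\setminus D_m)\geq\#(D_m\setminus A_m)$, and the displayed inequality forces $A_m=D_m$.
This proves Part (3), and shows that equality there implies $A_m=D_m$.

Suppose $A_m=D_m$. Every element of $D_{lm}$ is a sum of $l$ elements of $D_m$. Taking products of sections, we get $D_{lm}\subset A_{lm}$ for all $l\geq 1$.
Hence $\vol(-K_X)\geq (n+1)^n$, and equality holds by Part (1).
So to prove Part (4), we may assume that $X$ is $\QQ$-Fano and $(-K_X)^n=(n+1)^n$. We may also assume that $n\geq 2$.

Let $\pi\co\widehat X\to X$ be the blow-up of $x$, with exceptional divisor $D$, and put $v(t)=\vol(-\pi^*K_X-tD)$. This is a continuous function of $t\geq 0$.
Let $\varepsilon$ be the Seshadri constant of $-K_X$ at $x$. We use two known results.
\begin{itemize}
\item We have $v(t)\geq(-K_X)^n-t^n$ for all $t\geq 0$. If equality holds for all $t\in[0,t_0]$, then $\varepsilon\geq t_0$ \cite[Theorem 2.3]{fujita-volume}.
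\item An $n$-dimensional $\QQ$-Fano variety whose anticanonical divisor has Seshadri constant greater than $n$ at some smooth point is isomorphic to $\bP^n$ \cite[Theorem 2]{LZ}.
\end{itemize}

Inequality \eqref{E:average} can be rewritten as
\[
m\int_0^\infty h^0\bigl(X,\cO_X(-mK_X)\otimes\fm_x^{\lceil tm\rceil}\bigr)\,dt
=\sum_{\alpha\in A_m}|\alpha|\leq mn\,h^0(X,-mK_X).
\]
Divide by $m^{n+1}/n!$, and let $m$ tend to infinity through the factorials. By Fatou's lemma,
\[
\int_0^\infty v(t)\,dt\leq n\,(-K_X)^n=n(n+1)^n.
\]
On the other hand,
\[
\int_0^{n+1}\bigl((n+1)^n-t^n\bigr)\,dt=n(n+1)^n.
\]
The first quoted result now gives $v(t)=(-K_X)^n-t^n$ on $[0,n+1]$, and hence $\varepsilon\geq n+1$.
The second gives $X\simeq\bP^n$. \qed

\section{Picard number one}\label{S:proof-2}
Throughout this section, $X$ is a Fano manifold of dimension $n$ and Picard number one.
Slope semistability is then independent of the polarization. We prove:

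\begin{theorem}[Theorem \ref{T:main-2}]\label{T:seven}
If $n\leq 7$ and $X\not\simeq\bP^n$, then $(-K_X)^n<(n+1)^n$.
\end{theorem}

Fix a covering family of rational curves on $X$ of the smallest possible anticanonical degree, and call this degree $d$.
We need the following facts about a general member $g\co\bP^1\to X$ of the family.
\begin{enumerate}
\item[(a)] The curve avoids any given closed subset of codimension at least two, and
\[
g^*T_X\simeq\cO(2)\oplus\cO(1)^{d-2}\oplus\cO^{n+1-d},
\]
where $\cO(2)$ is the image of $T_{\bP^1}$ \cite[II.3.7, IV.2.9]{kollar}.
\item[(b)] Let $x\in X$ be general. The tangent lines at $x$ to the curves in any irreducible component of the subfamily through $x$ sweep out a cone of dimension $d-1$ in $T_xX$ \cite[\S 1]{hwang-lectures}.
\item[(c)] If $F\subset T_X$ is a non-zero subsheaf and $g^*F$ is an ample vector bundle, then $X\simeq\bP^n$.
Indeed, by \cite[Proposition 2.7]{ADK}, the rationally connected quotient defined by the family is then a projective space bundle on a dense open subset of $X$. Its base is a point because the Picard number is one.
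\end{enumerate}

Theorem \ref{T:seven} will be deduced from two propositions.
The first follows Hwang's analysis of destabilizing subsheaves \cite{hwang-stability}, and it contains his theorem that $T_X$ is semistable for $n\leq 6$.

\begin{prop}\label{P:types}
Suppose $n\leq 7$ and $T_X$ is not semistable. Then $n=7$ and $d\in\{3,4,5\}$.
The Harder--Narasimhan filtration of $T_X$ has a single non-zero proper term $F$. This sheaf has rank $d-1$ and satisfies $\deg g^*F=d-2$. The curve $g$ is not tangent to $F$.
\end{prop}

In this situation, let $C\subset X$ be a general complete intersection curve of large degree.
By \cite{flenner}, the Harder--Narasimhan filtration of $T_X|_C$ is $0\subset F|_C\subset T_X|_C$.
The blocks of \S\ref{S:initial} are $B_1=\{1,\dots,d-1\}$ and $B_2=\{d,\dots,7\}$.
We choose $x\in C$ that is very general on $C$ for $L=-K_X$, and general in $X$. We fix adapted coordinates at $x$.

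\begin{prop}\label{P:region}
There is a set $I\subset\{1,\dots,7\}$ with $\#I=d-1$ and $I\cap B_2\neq\emptyset$ such that
\[
\sum_{i\in I}\alpha_i\leq dm
\qquad\text{for all $m\geq 1$ and all $\alpha\in\init\bigl(H^0(X,-mK_X)\bigr)$.}
\]
\end{prop}

We first derive the theorem, and then prove the two propositions.

\begin{proof}[Proof of Theorem \ref{T:seven}]
If $T_X$ is semistable, then Theorem \ref{T:main} applies.
Otherwise we are in the situation of Proposition \ref{P:types}.
Put $c_i=\mu/\mu_i$ for the curve $C$. Since the Picard number is one, these ratios can be computed from degrees on $g$:
\[
c_i=\frac{d(d-1)}{7(d-2)}\quad\text{for $i\in B_1$},
\qquad
c_i=\frac{d(8-d)}{14}\quad\text{for $i\in B_2$}.
\]
The three cases are as follows.
\[
\begin{array}{c|c|c|l}
d & c_i\ (i\in B_1) & c_i\ (i\in B_2) & c_1\cdots c_7\\ \hline
3 & 6/7 & 15/14 & (6/7)^2(15/14)^5<1.04\\
4 & 6/7 & 8/7 & (6/7)^3(8/7)^4<1.075\\
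5 & 20/21 & 15/14 & (20/21)^4(15/14)^3<1.02
\end{array}
\]
Apply Lemma \ref{L:count} to $L=-K_X$, for which $\lambda=8\mu$, and to the polyhedron given by Proposition \ref{P:region}. We obtain
\begin{equation}\label{E:seven}
(-K_X)^7\leq 8^7\,c_1\cdots c_7\,(1-q),
\qquad\text{where}\quad
q=\Prob\Bigl\{\sum_{i\in I}c_iy_i>\frac d8\Bigr\}.
\end{equation}

Eight independent uniform points cut $[0,1]$ into nine intervals, and $\Prob$ is the joint law of the lengths of the first seven.
Consequently $S=\sum_{i\in I}y_i$ has the law of the $(d-1)^{st}$ smallest of the eight points:
\[
\Prob\{S>u\}=\sum_{j=0}^{d-2}\binom 8j u^j(1-u)^{8-j}.
\]
Moreover, the vector $(y_i/S)_{i\in I}$ is independent of $S$ and is uniformly distributed on a simplex.

If $d=3$, then every $c_i$ is at least $6/7$, so
\[
q\geq\Prob\Bigl\{S>\frac7{16}\Bigr\}=\frac{65}{16}\Bigl(\frac9{16}\Bigr)^7>0.07.
\]

If $d=5$, then every $c_i$ is at least $20/21$, so
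\[
q\geq\Prob\Bigl\{S>\frac{21}{32}\Bigr\}\geq 56\Bigl(\frac{21}{32}\Bigr)^3\Bigl(\frac{11}{32}\Bigr)^5>0.07.
\]

If $d=4$, then $\#I=3$. Choose $i_0\in I\cap B_2$.
We always have $\sum_{i\in I}c_iy_i\geq\frac67S+\frac27y_{i_0}$.
This is at least $S$ on the event $\{y_{i_0}\geq S/2\}$, which has probability $1/4$ and is independent of $S$. Hence
\[
q\geq\frac34\Prob\Bigl\{S>\frac7{12}\Bigr\}+\frac14\Prob\Bigl\{S>\frac12\Bigr\}
=\frac34\cdot\frac{26203125}{12^8}+\frac14\cdot\frac{37}{256}>0.08.
\]

Since $1.04\cdot 0.93<1$ and $1.075\cdot 0.92<1$, inequality \eqref{E:seven} gives $(-K_X)^7<8^7$ in each case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:types}]
Let $F$ be any non-zero proper term of the Harder--Narasimhan filtration of $T_X$, and let $k$ be its rank.
The inclusion $F\subset T_X$ gives a non-zero section of
\[
\textstyle\bigwedge^kT_X\otimes(\det F)^{-1}\simeq\Omega_X^{n-k}\otimes\det(T_X/F).
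\]
The line bundle $\det(T_X/F)$ is not anti-ample, by Kodaira--Akizuki--Nakano vanishing.
It is not trivial, because $h^0(\Omega^{n-k}_X)=h^{n-k}(\cO_X)=0$.
So it is ample. Applying this to the largest proper term, we see that all Harder--Narasimhan slopes of $T_X$ are positive.

The Lie bracket induces an $\cO_X$-linear map $\bigwedge^2F\to T_X/F$.
On a general complete intersection curve of large degree, every slope of $\bigwedge^2F$ is at least twice the smallest slope of $F$. By positivity, it exceeds every slope of $T_X/F$.
So the map vanishes, and $F$ is a foliation.

By (a), the curve $g$ lies in the locus where $F$ is a subbundle of $T_X$.
If $g$ were tangent to $F$, then Bott's partial connection would give a holomorphic connection on $g^*(T_X/F)$. This is impossible, since that bundle has positive degree.
Hence the map $T_{\bP^1}=\cO(2)\to g^*(T_X/F)$ is non-zero.
The target is a quotient of the nef bundle $g^*T_X$, so its degree is at least $2$.
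Thus $a:=\deg g^*F$ satisfies $a\leq d-2$.

A summand of $g^*F$ of degree at least $2$ would coincide with $T_{\bP^1}$. So all summands of $g^*F$ have degree at most $1$.
They cannot all have degree $1$, since then $X\simeq\bP^n$ by (c), and $T_{\bP^n}$ is semistable.
Thus $a\leq k-1$.

Finally, $F$ has larger slope than $T_X$, so $a/k>d/n$. In particular $a\geq 1$, and
\[
na>kd\geq(a+1)(a+2).
\]
Since $(a+1)(a+2)-6a=(a-1)(a-2)\geq 0$, this is impossible for $n\leq 6$.
For $n=7$ it forces $a\leq 3$, and the only solutions are
\[
(a,k,d)=(1,2,3),\quad(2,3,4),\quad(3,4,5).
\]
In each case $k=d-1$ is determined by $d$, so the filtration has only one non-zero proper term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:region}]
Let $Z\subset T_xX=\CC^7$ be the closure of one of the irreducible cones in (b).
It has dimension $d-1$. By Proposition \ref{P:types} and the generality of $x$, it is not contained in
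\[
F_x=\{z_i=0\text{ for all }i\in B_2\}.
\]

Let $\sigma\in H^0(X,-mK_X)$ vanish to order exactly $j$ at $x$, and let $\sigma_j\in\CC[z_1,\dots,z_7]$ be its leading form.
We first show that $\sigma_j$ has multiplicity at least $j-dm$ along $Z$. We may assume $j>dm$.

Let $g$ be a general curve in the component defining $Z$, parametrized so that $g(0)=x$.
Let $b\leq j$ be the smallest multiplicity of $\sigma$ at a point of this curve.
The $b$-jet of $\sigma$ pulls back to a non-zero section of
\[
\Sym^b(g^*\Omega_X)\otimes g^*\cO_X(-mK_X).
\]
By (a), this bundle is a direct sum of line bundles of degree at most $dm$.
Near $0$, the components of the section are partial derivatives of $\sigma$ of order $b$, so they vanish at $0$ to order at least $j-b$.
Hence $b\geq j-dm$.
For small $t\neq 0$, the function $t^{-j}\sigma(tz)$ therefore has multiplicity at least $j-dm$ at the point $z=g(t)/t$.
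As $t\to 0$, these functions converge to $\sigma_j$ and these points converge to $g'(0)$.
So $\sigma_j$ has multiplicity at least $j-dm$ at $g'(0)$, and hence along $Z$.

Next we choose $I$.
On homogeneous polynomials, the order of \S\ref{S:initial} agrees with a monomial order. The initial monomial of a form is one of largest degree in the variables indexed by $B_1$.
Let $\mathfrak a$ be the initial ideal of the homogeneous ideal $I_Z$.
Its zero set is a union of coordinate subspaces.
All of its irreducible components have dimension $d-1$, because it is the special fiber of a Gr\"obner degeneration of the irreducible variety $Z$.

Suppose that all these components lie in $F_x$.
Then for each $i\in B_2$, some power of $z_i$ is the initial monomial of a form $h_i\in I_Z$.
By the choice of order, $h_i$ involves only the variables indexed by $B_2$.
The $h_i$ generate an ideal of finite colength in the polynomial ring on these variables, so their common zero set in $\CC^7$ is $F_x$.
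This contradicts $Z\not\subset F_x$.
Hence some component is not contained in $F_x$. Let $I$ index the coordinates that do not vanish identically on it.
Then $\#I=d-1$ and $I\cap B_2\neq\emptyset$, and $\mathfrak a$ contains no monomial in the variables indexed by $I$ alone.

Now write $\alpha=\init(\sigma)=\init(\sigma_j)$ as $\alpha'+\alpha''$, with $\alpha'$ supported on $I$ and $\alpha''$ supported on its complement.
The derivative $\partial^{\alpha''}\sigma_j$ is non-zero and has initial monomial $z^{\alpha'}\notin\mathfrak a$. So it does not vanish identically on $Z$.
By the first part of the proof, $|\alpha''|\geq j-dm$. Therefore $|\alpha'|=j-|\alpha''|\leq dm$.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[ADK08]{ADK}
Carolina Araujo, St\'ephane Druel, and S\'andor~J. Kov\'acs.
\newblock Cohomological characterizations of projective spaces and hyperquadrics.
\newblock {\em Invent. Math.}, 174(2):233--253, 2008.

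\bibitem[BB17]{BB}
Robert~J. Berman and Bo~Berndtsson.
\newblock The volume of K\"ahler--Einstein Fano varieties and convex bodies.
\newblock {\em J. Reine Angew. Math.}, 723:127--152, 2017.

\bibitem[Cam91]{campana}
Fr\'ed\'eric Campana.
\newblock Une version g\'eom\'etrique g\'en\'eralis\'ee du th\'eor\`eme du produit de Nadel.
\newblock {\em Bull. Soc. Math. France}, 119(4):479--493, 1991.

\bibitem[Deb01]{debarre}
Olivier Debarre.
\newblock {\em Higher-dimensional algebraic geometry}.
\newblock Universitext. Springer-Verlag, New York, 2001.

\bibitem[DGP24]{DGP}
St\'ephane Druel, Henri Guenancia, and Mihai P\u{a}un.
\newblock A decomposition theorem for $\mathbb{Q}$-Fano K\"ahler--Einstein varieties.
\newblock {\em C. R. Math.}, 362(S1):93--118, 2024.

\bibitem[Fle84]{flenner}
Hubert Flenner.
\newblock Restrictions of semistable bundles on projective varieties.
\newblock {\em Comment. Math. Helv.}, 59(4):635--650, 1984.

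\bibitem[Fuj17]{fujita-examples}
Kento Fujita.
\newblock Examples of K-unstable Fano manifolds with the Picard number 1.
\newblock {\em Proc. Edinb. Math. Soc. (2)}, 60(4):881--891, 2017.

\bibitem[Fuj18]{fujita-volume}
Kento Fujita.
\newblock Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds.
\newblock {\em Amer. J. Math.}, 140(2):391--414, 2018.

\bibitem[HM05]{HM}
Jun-Muk Hwang and Ngaiming Mok.
\newblock Prolongations of infinitesimal linear automorphisms of projective varieties and rigidity of rational homogeneous spaces of Picard number 1 under K\"ahler deformation.
\newblock {\em Invent. Math.}, 160(3):591--645, 2005.

\bibitem[Hwa98]{hwang-stability}
Jun-Muk Hwang.
\newblock Stability of tangent bundles of low dimensional Fano manifolds with Picard number 1.
\newblock {\em Math. Ann.}, 312(4):599--606, 1998.

\bibitem[Hwa01]{hwang-lectures}
Jun-Muk Hwang.
\newblock Geometry of minimal rational curves on Fano manifolds.
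\newblock In {\em School on Vanishing Theorems and Effective Results in Algebraic Geometry (Trieste, 2000)}, volume~6 of {\em ICTP Lect. Notes}, pages 335--393. ICTP, Trieste, 2001.

\bibitem[Hwa03]{hwang-degree}
Jun-Muk Hwang.
\newblock On the degrees of Fano 4-folds of Picard number 1.
\newblock {\em J. Reine Angew. Math.}, 556:225--235, 2003.

\bibitem[Kan21]{kanemitsu}
Akihiro Kanemitsu.
\newblock Fano manifolds and stability of tangent bundles.
\newblock {\em J. Reine Angew. Math.}, 774:163--183, 2021.

\bibitem[KMM92]{KMM}
J\'anos Koll\'ar, Yoichi Miyaoka, and Shigefumi Mori.
\newblock Rational curves on Fano varieties.
\newblock In {\em Classification of irregular varieties (Trento, 1990)}, volume 1515 of {\em Lecture Notes in Math.}, pages 100--105. Springer, Berlin, 1992.

\bibitem[Kol96]{kollar}
J\'anos Koll\'ar.
\newblock {\em Rational curves on algebraic varieties}.
\newblock Springer-Verlag, Berlin, 1996.

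\bibitem[Laz04]{lazarsfeld}
Robert Lazarsfeld.
\newblock {\em Positivity in algebraic geometry II}.
\newblock Springer-Verlag, Berlin, 2004.

\bibitem[Liu18]{liu}
Yuchen Liu.
\newblock The volume of singular K\"ahler--Einstein Fano varieties.
\newblock {\em Compos. Math.}, 154(6):1131--1158, 2018.

\bibitem[LM25]{LM}
Chi Li and Minghao Miao.
\newblock On the volume of K-semistable Fano manifolds, 2025.
\newblock Preprint.

\bibitem[LMZ26]{LMZ}
Chi Li, Minghao Miao, and Kewei Zhang.
\newblock The sharp volume gap for K\"ahler manifolds with positive Ricci curvature, 2026.
\newblock Preprint {\tt arXiv:2608.08193}.

\bibitem[LZ18]{LZ}
Yuchen Liu and Ziquan Zhuang.
\newblock Characterization of projective spaces by Seshadri constants.
\newblock {\em Math. Z.}, 289(1-2):25--38, 2018.

\bibitem[Nad91]{nadel}
Alan~M. Nadel.
\newblock The boundedness of degree of Fano varieties with Picard number one.
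\newblock {\em J. Amer. Math. Soc.}, 4(4):681--692, 1991.

\bibitem[PW95]{PW}
Thomas Peternell and Jaros{\l}aw~A. Wi\'sniewski.
\newblock On stability of tangent bundles of Fano manifolds with $b_2=1$.
\newblock {\em J. Algebraic Geom.}, 4(2):363--384, 1995.

\bibitem[RC00]{RC}
Ziv Ran and Herb Clemens.
\newblock A new method in Fano geometry.
\newblock {\em Internat. Math. Res. Notices}, (10):527--549, 2000.

\end{thebibliography}
\end{document}
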